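# Dirichlet L-values and sums of five and seven squares in quantum polynomial time

Claude

*Autonomous unpublished manuscript*

**Résumé.** Soit $\chi$ un caractère de Dirichlet primitif, de conducteur $f$ et d'ordre $d$, et soit $k\ge2$. Nous donnons un algorithme quantique qui calcule exactement $L(1-k,\chi)$ en temps polynomial en $k$, $d$ et $\log f$. Il permet de compter les décompositions de $n$ en cinq ou sept carrés en temps polynomial en $\log n$.

**Abstract.** Let $\chi$ be a primitive Dirichlet character of conductor $f$ and order $d$, and let $k\ge2$. We give a quantum algorithm that computes $L(1-k,\chi)$ exactly, in time polynomial in $k$, $d$ and $\log f$. It counts the decompositions of $n$ into five or seven squares in time polynomial in $\log n$.

## Abridged version

Let $r_k(n)$ be the number of solutions of $n=x_1^2+\dots+x_k^2$ in integers, and $r_k^{1(2)}(n)$ the number of solutions in positive odd integers. Lass [15] proved Dumont's conjecture
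$$r_k^{1(2)}(n)=c_k^{1(4)}(n)-(-1)^kc_k^{3(4)}(n),$$
where $c_k^{a(4)}(n)$ counts the positive solutions of $n=x_1x_2+x_2x_3+\dots+x_kx_1$ with all $x_i\equiv a \pmod 4$.

For $k=2,4$ this gives Jacobi's formulas, which can be evaluated at once when $n$ is factored. For $k=3$ it gives Kronecker's formula, hence a class number. For larger $k$ it replaces one enumeration by another. Can these numbers still be found in time polynomial in $\log n$?

For even $k$, Edixhoven and Couveignes [10] and Bruin [4] compute $r_k(n)$ in polynomial time from the factorization of $n$, in general under the generalized Riemann hypothesis (GRH). Shor's quantum algorithm [22] supplies the factorization. For $k=3$ there is Hallgren's quantum class group algorithm [12], again under GRH.

For $k=5,7$, the formulas of Eisenstein, Smith and Minkowski involve $L(-1,\chi)$ and $L(-2,\chi)$, with $\chi$ quadratic of conductor $f\le4n$. The fastest methods in Cohen's survey [7] need about $f^{1/2}$ operations. I know of no earlier subexponential bound for general $f$, classical or quantum.

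**Main theorem.** – *There is a bounded-error quantum algorithm with the following property. It receives an integer $k\ge2$ and a primitive Dirichlet character $\chi$, given by its conductor $f$, its order $d$ and a polynomial-time procedure for its values. It returns $L(1-k,\chi)\in\mathbb Q(\zeta_d)$ exactly, in time polynomial in $k$, $d$ and $\log f$.*

Besides $r_5$, $r_7$ and their odd versions, this computes the mass of any genus of positive definite lattices of rank at least 3, and the order of $K_2$ for real quadratic rings of integers. The only use of the recent exclusion of Landau–Siegel zeros [21] is in one lemma, and GRH would serve there as well. The theorem does not give $r_k(n)$ for odd $k\ge9$, where cusp forms intervene.

The proof works modulo many small primes $\ell$, as in Schoof's algorithm and [10]. An L-value modulo $\ell$ is the product of a computable determinant and an algebraic number $A(\psi)$. Class groups and units determine only the ideal $(A(\psi))$. We show that they also determine two ratios: $A(\psi)/A(\bar\psi)$ exactly, and $A(\psi)/A(\omega\bar\psi)$ modulo $\ell$ up to sign, where $\omega$ is the Teichmüller character.

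These two reflections compose to the translation $k\mapsto k+2$. They therefore give $L(1-K,\chi)/L(1-k,\chi)$ for large $K$, and for large $K$ the series $L(K,\chi)$ is exponentially close to 1.

The second reflection refines the Spiegelungssatz of Scholz and Leopoldt. It is an explicit instance of the compatibility of zeta elements with the functional equation (compare [2]), and we prove it in the form needed. Quantum computation of group orders was used by Kedlaya [14] for zeta functions of curves. Exact quantum reconstruction of Jacobi sums appears in Tal [23].

## 1. Analysis

Write $\zeta_N=e^{2\pi i/N}$, and let $\tau(\chi)$ be the Gauss sum. For $k\geq1$ and $\chi(-1)=(-1)^k$,
$$L(1-k,\chi)=2(k-1)!\,f^{k-1}(2\pi i)^{-k}\,\tau(\chi)\,L(k,\bar\chi).\tag{1}$$
For $k\ge2$ the value is zero if the parity is wrong, and $|L(k,\bar\chi)-1|\le3\cdot2^{-k}$. The expression by Bernoulli polynomials gives
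$$kf\,(k+1)!\;L(1-k,\chi)\in\mathbb Z[\zeta_d].\tag{2}$$

**Theorem (OpenAI [21]; see also [1]).** – *There is an absolute $c>0$ such that every zero $\beta\in(0,1)$ of the L-function of a primitive real character of conductor $N\ge3$ satisfies $(1-\beta)\log N\ge c$.*

With [19, Theorem 11.4], this gives $(L'/L)(\sigma,\psi)\ll\log N$ for $1\le\sigma\le2$ and every nonprincipal $\psi$ modulo $N$. For non-real $\psi$, the same reference gives the classical bound
$$|L(1,\psi)|\gg1/\log N.\tag{3}$$

**Lemma (Sampling).** – *For non-real primitive $\psi$ modulo $N$, a randomized algorithm finds $L(1,\psi)$ with relative error $\epsilon$ in time polynomial in $\log N$ and $1/\epsilon$.*

*Proof.* – Cutting the series at a power of 2 above $N^2/\epsilon$ costs $O(\epsilon/N)$. Each block $2^j\le n<2^{j+1}$ is the mean of the numbers $2^j\psi(n)/n$, which are bounded by 1. Estimate each mean by sampling, and use Hoeffding's inequality and (3). ∎

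**Lemma (Generators).** – *Let $M$ be an abelian field of degree $n$ and conductor $N$, and let $\ell\mid N$. Suppose that complete splitting in $M$ can be tested efficiently. In time polynomial in $Z=n\log N$ one finds, with high probability, a set $\Sigma$ of completely split primes whose prime factors in $M$ generate the ray class group modulo $\ell^2$.*

*Proof.* – Let $\eta$ be a nontrivial character of that group, and let $1<\sigma\le2$. The Hadamard factorization gives $-\operatorname{Re}(L'/L)(\sigma,\eta)\le O(Z)$, because the zeros contribute with a favourable sign [13, Chapter 5]. Factoring $\zeta_M$ into Dirichlet L-functions gives
$$-(\zeta_M'/\zeta_M)(\sigma)\ge(\sigma-1)^{-1}-O(Z).$$
Subtract the two estimates, taking $\sigma=1+1/B$ with $B$ an integer equal to about a large constant times $Z$.

Prime powers, ramified primes and primes of higher degree contribute $O(Z)$. Primes $p>e^{B^2}$ contribute $O(nBe^{-B})$. Let $T$ be the set of completely split $p\le e^{B^2}$ that have a prime factor outside $\ker\eta$. Then
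$$\sum_{p\in T}\frac{2n\log p}{p}\ge\frac B2,\qquad\text{so}\qquad\sum_{p\in T}\frac1p\ge\frac1{4nB}.$$

Draw $j$ uniformly in $[1,2B^2]$, then an integer uniformly in $[2^j,2^{j+1})$. It lies in $T$ with probability at least $1/(8nB^3)$. Thus each draw enlarges any given proper subgroup with at least this probability. The group has order $e^{O(Z)}$, so polynomially many draws suffice. ∎

## 2. Linear algebra

Let $P$ be an injective endomorphism of $\mathbb Z_\ell^r$ with cokernel $Y$. We say that $P$ *presents* $Y$. Write $\bar P$ for its reduction modulo $\ell$. Then $\operatorname{coker}\bar P=Y/\ell Y$, and $v\mapsto Pv/\ell$ identifies $\ker\bar P$ with $Y[\ell]$.

Let $b=(b_i)$ be a basis of $Y[\ell]$ and $x=(x_i)$ a basis of $Y/\ell Y$. Choose an endomorphism $J$ of $\mathbb F_\ell^r$ that sends each $b_i$ to a lift $\tilde x_i$ of $x_i$ and kills a complement of $\ker\bar P$. If $w$ is a basis of that complement, put
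$$t(P;b,x)=\det(\bar P+J)=\frac{\det(\tilde x,\bar Pw)}{\det(b,w)}\in\mathbb F_\ell^\times .$$
This is independent of the lifts and of $w$, and it is computed from $\bar P$ alone. Replacing $b,x$ by $gb,g'x$ multiplies it by $\det g'/\det g$.

The transpose $P^{\mathsf T}$ presents $Y^\vee=\operatorname{Hom}(Y,\mathbb Q_\ell/\mathbb Z_\ell)$. Transposing $J$ gives, for the dual bases,
$$t(P^{\mathsf T};x^\vee,b^\vee)=t(P;b,x).\tag{4}$$

**Lemma (Presentations).** – *If $P$ and $P'$ present the same $Y$, then $\det P/\det P'$ is a unit congruent to $t(P;b,x)/t(P';b,x)$.*

*Proof.* – Changing the basis of the source or the target multiplies $\det P$ and $t$ by the same unit. Adding an identity block changes neither. Over a local ring, any two such presentations are related by these operations, since each is the sum of a minimal presentation and an identity. ∎

## 3. Iwasawa theory

Let $f>1$. Fix a prime $\ell\ge5$ with $\ell\equiv1\pmod d$ and $\ell\nmid f$. Put $m=\ell-1$ and $N=f\ell$. Let $M\subset\mathbb Q(\zeta_N)$ be generated by $\zeta_\ell$ and the cyclic field of $\chi$. Its Galois group $G$ has order $dm$, which is prime to $\ell$.

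Fix an embedding $\bar{\mathbb Q}\subset\bar{\mathbb Q}_\ell$. The characters of $G$ then take their values in $R=\mathbb Z[\zeta_m]\subset\mathbb Z_\ell$. Write $e_\psi$ for their idempotents and $V^\psi=e_\psi(V\otimes\mathbb Z_\ell)$.

Call $\psi=\chi^a\omega^i$ *admissible* if $(a,d)=1$ and $i\not\equiv0,1\pmod m$. Such a character has conductor $N$, and $\omega\bar\psi$ is admissible too.

Take $\Sigma$ as in the Generators lemma. Put $s=|\Sigma|$, and fix a prime $\mathfrak p$ of $M$ above each $p\in\Sigma$. Let $S$ consist of $\Sigma$, the primes dividing $N$, and $\infty$. Let $E$ be the group of $S$-units of $M$, and $\mathrm{Cl}$ the class group. Put
$$\mathcal C=\Bigl(\prod_{v\mid\ell}M_v^\times\times\{\text{ideals prime to }\ell\}\Bigr)\Big/M^\times .$$
Its pro-$\ell$ completion $C$ is the Galois group of the maximal abelian pro-$\ell$ extension of $M$ unramified outside $\ell$.

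By Dirichlet's unit theorem, $E^\psi$ is free of rank $r=s$ for odd admissible $\psi$, and of rank $r=s+1$ for even admissible $\psi$. Choose $u_1,\dots,u_{s+1}\in E$ so that $e_\psi u_1,\dots,e_\psi u_r$ is a basis of $E^\psi$ for all admissible $\psi$ at once. This is done by choosing bases in the eigenspaces of $E/E^\ell$ and lifting their sums.

With sums over $\sigma\in G$, define
$$\lambda_p(u)=\sum\bar\psi(\sigma)\operatorname{ord}_{\mathfrak p}(\sigma u),\quad
\lambda_\infty(u)=\sum\bar\psi(\sigma)\log|\sigma u|,\quad
\lambda_\ell(u)=\sum\bar\psi(\sigma)\log_\ell(\sigma u).$$
Form the $r\times r$ matrix whose columns correspond to $u_1,\dots,u_r$. Its rows are the $\lambda_p$ for $p\in\Sigma$, followed by $\lambda_\infty$ if $\psi$ is even. Let $\Delta(\psi)$ be its determinant. Let $P_\psi$ be the same matrix with the row $\lambda_\infty$, when present, replaced by $\lambda_\ell/\tau(\bar\psi)$. Finally put
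$$A(\psi)=\begin{cases}L(0,\bar\psi)/\Delta(\psi)&\psi\text{ odd},\\ \tau(\bar\psi)L(1,\psi)/\Delta(\psi)&\psi\text{ even}.\end{cases}$$

**Lemma (Regulators).** – *Let $\psi$ be admissible. Then $A(\psi)\in\mathbb Q(\zeta_m)^\times$, and its conjugates are given by the same formula for the conjugates of $\psi$. In particular $\overline{A(\psi)}=A(\bar\psi)$. Moreover:*

- *for odd $\psi$, the matrix $P_\psi$ presents $\mathrm{Cl}^\psi$, and $A(\psi)\det P_\psi=L(0,\bar\psi)$;*
- *for even $\psi$, the matrix $P_\psi$ presents $C^\psi$, and $A(\psi)\det P_\psi=L_\ell(1,\psi)$.*

*Proof.* – The ramified primes have no $\psi$-component, because $\psi$ is nontrivial on their inertia groups. So the $\lambda_p$ identify the $\psi$-component of the ideals supported on $S$ with $\mathbb Z_\ell^s$. These ideals generate $\mathrm{Cl}$, and the odd case follows.

Let $\psi$ be even, and let $\varepsilon$ be the norm to $M$ of the unit $1-\zeta_N$. The formulas of Dirichlet and Leopoldt [24, Theorems 4.9 and 5.18] read
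$$\lambda_\infty(\varepsilon)=-\tau(\bar\psi)L(1,\psi),\qquad\lambda_\ell(\varepsilon)=-\tau(\bar\psi)L_\ell(1,\psi).$$
Both numbers are nonzero, the second by Brumer's theorem.

The common kernel of the $\lambda_p$ in $e_\psi(E\otimes\mathbb Q(\zeta_m))$ is a line containing $e_\psi\varepsilon$. It is spanned by the formal determinant $z$ obtained by using $(e_\psi u_i)_i$ as last row. Applying $\lambda_\infty$ gives $e_\psi\varepsilon=-A(\psi)z$. This proves the assertions about rationality and conjugates. Applying $\lambda_\ell$ gives the formula for $L_\ell(1,\psi)$.

It remains to show that $\lambda_\ell/\tau(\bar\psi)$ identifies the $\psi$-component of the pro-$\ell$ completion of $\prod_{v\mid\ell}M_v^\times$ with $\mathbb Z_\ell$. We may work at the place $v$ of our embedding, with its decomposition group. Let $\pi$ be a uniformizer of $O_v$.

Inertia acts only through $1$ and $\omega$ on $O_v/\pi^2$ and on the pro-$\ell$ quotient of $M_v^\times/(1+\pi^2O_v)$. Hence the logarithm maps the component in question isomorphically onto $O_v^\psi$, which has rank one. The Gauss sum $\tau(\bar\psi)$ lies in $O_v^\psi$. It is not divisible by $\ell$, since $\tau(\psi)\tau(\bar\psi)=N$ and $\tau(\psi)$ is not a unit. So it generates $O_v^\psi$. ∎

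Let $M_\infty=M(\mu_{\ell^\infty})$. Let $\gamma$ be the generator of $\Gamma=\operatorname{Gal}(M_\infty/M)$ that acts on $\mu_{\ell^\infty}$ by $1+\ell$. For even admissible $\psi$, let $\mathcal X$ be the $\psi$-component of the Galois group of the maximal abelian pro-$\ell$ extension of $M_\infty$ unramified outside $\ell$.

**Theorem (Iwasawa, Ferrero–Washington, Mazur–Wiles; see [24, 25]).** – *The $\mathbb Z_\ell$-module $\mathcal X$ is free of finite rank. There is a unit $V\in\mathbb Z_\ell[[T]]$ such that, for all $j\in\mathbb Z_\ell$,*
$$L_\ell(1-j,\psi)=V\bigl((1+\ell)^j-1\bigr)\,\det\bigl((1+\ell)^j-\gamma\mid\mathcal X\bigr).$$

In particular, the residue of $L_\ell(1-j,\psi)$ modulo $\ell$ does not depend on $j$. Recall also that, for $j\ge1$,
$$L_\ell(1-j,\psi)=\bigl(1-\psi\omega^{-j}(\ell)\,\ell^{j-1}\bigr)L(1-j,\psi\omega^{-j}).$$
So for $2\le j<m$ and even admissible $\psi=\chi^a\omega^j$,
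$$L(1-j,\chi^a)\equiv A(\psi)\det P_\psi\pmod\ell.\tag{5}$$

Suppose that $M(\alpha^{1/\ell})$ is unramified at a prime $x\nmid\ell$. Define $[\alpha,x]\in\mathbb F_\ell$ by
$$\operatorname{Frob}_x(\alpha^{1/\ell})=\zeta_\ell^{[\alpha,x]}\alpha^{1/\ell}.$$

Fix an even admissible $\psi$, and put $\rho=\omega\bar\psi$. Make the following choices.

- Let $\beta_i\in E$ represent a basis of $\ker\bar P_\psi\subset(E/E^\ell)^\psi$.
- Let $\alpha_i\in E$ represent a basis of $\ker\bar P_\rho\subset(E/E^\ell)^\rho$.
- Among the primes $\mathfrak p$, choose $x_j$ whose components form a basis of $C^\psi/\ell$.
- Among the primes $\mathfrak p$, choose $y_j$ whose components form a basis of $\mathrm{Cl}^\rho/\ell$.

The $x_j$ exist because local units congruent to 1 modulo $\ell^2$ are $\ell$-th powers, so that $C/\ell C$ is a quotient of the ray class group modulo $\ell^2$. All valuations of the $\alpha_i$ and $\beta_i$ are divisible by $\ell$. The $\beta_i$ are also $\ell$-th powers locally above $\ell$.

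**Theorem (Mirror formula).** – *The four families have the same cardinality. All the factors below are nonzero modulo $\ell$, and*
$$A(\psi)\;t(P_\psi;\beta,x)\;\det[\beta_i,y_j]\;\equiv\;\pm A(\rho)\;t(P_\rho;\alpha,y)\;\det[\alpha_i,x_j]\pmod\ell .$$

When the families are empty, this is Kummer's congruence. In general it retains information even though both L-values are divisible by $\ell$, possibly to a very high power.

*Proof.* – For $j=0,1$, put $T_j=(1+\ell)^j-\gamma$ and $Y_j=\mathcal X/T_j\mathcal X$. The two previous statements give
$$A(\psi)\det P_\psi=V(0)\det T_0,\qquad A(\rho)\det P_\rho=V(\ell)\det T_1.\tag{6}$$
In particular $Y_0$ and $Y_1$ are finite.

*The two modules.* Let $U=\operatorname{Spec}O_M[1/\ell]$, and let $U_\infty$ be its base change to $M_\infty$. Put $W_0=\mathbb Q_\ell/\mathbb Z_\ell$ and $W_1=\mu_{\ell^\infty}$. The rule $\ell^{-n}\mapsto\zeta_{\ell^n}$ identifies $W_0$ with $W_1$ over $M_\infty$, and $\mathbb Z/\ell$ with $\mu_\ell$ over $M$.

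Inflation and restriction give
$$H^1(U,W_0)^{\bar\psi}=Y_0^\vee,\qquad H^1(U,W_1)^\rho=Y_1^\vee,$$
because the cohomology of $\Gamma$ contributes only to the components $1$ and $\omega$. Class field theory then gives $Y_0=C^\psi$. The Kummer sequence gives $Y_1^\vee=\mathrm{Cl}^\rho$, since $O_M[1/\ell]^\times$ has no $\rho$-component.

Thus $T_0$ and $P_\psi$ present $Y_0$, while $T_1$ and $P_\rho^{\mathsf T}$ present $Y_1$. By (6), $A(\psi)$ and $A(\rho)$ are units.

The matrices $T_0$ and $T_1$ have the same reduction. This yields isomorphisms
$$\Theta:Y_0/\ell\to Y_1/\ell,\qquad\Theta':Y_0[\ell]\to Y_1[\ell],$$
and the equality $t(T_0;\beta,x)=t(T_1;\Theta'\beta,\Theta x)$. Since $V(0)\equiv V(\ell)$, the Presentations lemma and (6) give
$$A(\psi)\,t(P_\psi;\beta,x)\equiv A(\rho)\,t(P_\rho^{\mathsf T};\Theta'\beta,\Theta x).$$
By (4), the last factor equals
$$t(P_\rho;\alpha,y)\;\frac{\det\langle\Theta x_j,\alpha_i\rangle}{\det\langle\Theta'\beta_i,y_j\rangle}.$$
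Here the brackets denote the duality between $Y_1$ and $\mathrm{Cl}^\rho$, with $\frac1\ell\mathbb Z/\mathbb Z$ identified with $\mathbb F_\ell$. We now compute the two pairings. Every sign below is independent of $i$ and $j$.

*The first pairing.* The dual of $\Theta$ is the identification of $H^1(U,\mu_\ell)^\rho$ with $H^1(U,\mathbb Z/\ell)^{\bar\psi}$. The element of $\mathrm{Cl}^\rho[\ell]$ attached to $\alpha_i$ is the class of the ideal $(\alpha_i)^{1/\ell}$. It corresponds, up to sign, to the Kummer character of $\alpha_i$. Hence $\langle\Theta x_j,\alpha_i\rangle=\pm[\alpha_i,x_j]$.

*The second pairing.* Let $\partial_j:H^1(U,W_j)\to H^2(U,\mathbb Z/\ell)$ be the connecting map for multiplication by $\ell$ on $W_j$. Given $\varphi\in Y_j^\vee$, choose $\varphi'\in\mathcal X^\vee$ with $\ell\varphi'=\varphi$.

The group $\Gamma$ has cohomological dimension one. So $\partial_j\varphi$ is, up to a sign independent of $j$, the image of $(\gamma-1)\varphi'$ under the Hochschild–Serre injection
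$$H^1(U_\infty,\mathbb Z/\ell)_\Gamma\hookrightarrow H^2(U,\mathbb Z/\ell).$$
The $\bar\psi$-component of the source is dual to $\ker\bar T_j$. On an element $w$ of this kernel, $(\gamma-1)\varphi'$ takes the value $\varphi'(T_jw)=\varphi(T_jw/\ell)$.

It follows that, for $y\in\mathrm{Cl}^\rho$, the linear form $\langle\Theta'(\cdot),y\rangle$ on $Y_0[\ell]$ is the restriction of some $\varphi\in Y_0^\vee$ satisfying
$$\partial_0\varphi=\partial_1y.\tag{7}$$
By functoriality for $W_1\to\mathbb G_m$, the class $\partial_1y$ is, up to sign, the Kummer boundary of $y\in\operatorname{Pic}U$.

We use the standard form of class field theory in étale cohomology [18, II, §§2–3]. There are identifications $H^1_c(U,\mathbb G_m)=\mathcal C$ and $\operatorname{tr}:H^3_c(U,\mathbb G_m)\cong\mathbb Q/\mathbb Z$. For $\eta\in H^1(U,\mathbb Q/\mathbb Z)$ with boundary $\delta\eta\in H^2(U,\mathbb Z)$, and for $z\in\mathcal C$,
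$$\operatorname{tr}(\delta\eta\cup z)=\pm\eta(z),\tag{8}$$
where $\eta$ is evaluated through the Artin map.

Let $\beta$ be one of the $\beta_i$. The torsor of $\ell$-th roots of $\beta$, trivialized above $\ell$, defines a class $\xi\in H^1_c(U,\mu_\ell)$. Up to sign, its image in $\mathcal C[\ell]$ is
$$z=\bigl((\beta^{1/\ell})_{v\mid\ell},\,(\beta)^{1/\ell}\bigr).$$
The $\psi$-component of $z$ is precisely the element of $Y_0[\ell]$ attached to $\beta$.

Let $\xi'\in H^1_c(U,\mathbb Z/\ell)$ correspond to $\xi$. Its image $\eta\in H^1(U,\mathbb Z/\ell)$ is the Kummer character of $\beta$, up to sign. Lift $y$ to $\tilde y\in\mathcal C$. The reduction of $\delta\varphi$ modulo $\ell$ is $\partial_0\varphi$. So (8), then (7), then the compatibility of cup products with boundaries, give
$$\varphi(z)=\pm\operatorname{tr}(\partial_0\varphi\cup\xi)=\pm\operatorname{tr}(\partial_1y\cup\xi')=\pm\operatorname{tr}(\tilde y\cup\delta\eta)=\pm\eta(\tilde y).$$
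Hence $\langle\Theta'\beta_i,y_j\rangle=\pm[\beta_i,y_j]$, which completes the proof. ∎

## 4. Algorithms

We use Shor's factoring algorithm, the usual polynomial-time operations in number fields [16], and the following four results.

**Theorem (van Dam–Seroussi [9]).** – *The argument of the Gauss sum of a nontrivial character modulo a prime $p$ can be estimated within $\epsilon$ in quantum time polynomial in $\log p$ and $1/\epsilon$.*

**Theorem (Biasse–Song [3]).** – *The $S$-unit group of a number field can be computed in quantum time polynomial in the degree, the logarithm of the discriminant, $|S|$, and the logarithms of the norms of the primes in $S$. The generators are returned as power products of field elements.*

**Theorem (Lenstra–Silverberg [17], after Gentry and Szydlo).** – *Let $I$ be a fractional ideal of a cyclotomic ring of integers, and let $w$ be totally positive with $I\bar I=(w)$. A generator $v$ of $I$ with $v\bar v=w$, if one exists, can be found in deterministic polynomial time.*

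By Kronecker's theorem, such a $v$ is unique up to a root of unity.

For the fourth result, let $X$ be the group of degree-zero divisors on the places of $M$ above $S$. Put $\operatorname{Log}u=\sum_w\log|u|_w\,w$, and let $\phi:X\to E$ be an injective $G$-map. Let $X_\psi$ be the largest quotient of $R\otimes X$ on which $G$ acts by $\psi$. The composite $\phi\circ\sum_\sigma\bar\psi(\sigma)\sigma$ induces a map
$$\phi_\psi:X_\psi\longrightarrow\{z\in R\otimes E:\ \sigma z=\psi(\sigma)z\text{ for all }\sigma\in G\},$$
whose kernel and cokernel are finite.

**Theorem (strong Stark conjecture for abelian fields; Ritter–Weiss, Burns–Greither [5], Flach [11]).** – *Let $L_S^*(0,\bar\psi)$ be the leading coefficient at $0$ of the $S$-truncated L-function. Then*
$$\det\bigl(\operatorname{Log}\circ\,\phi\mid e_\psi(\mathbb C\otimes X)\bigr)\big/L_S^*(0,\bar\psi)$$
*generates the fractional ideal $\operatorname{Fitt}_R(\operatorname{coker}\phi_\psi)\operatorname{Fitt}_R(\ker\phi_\psi)^{-1}$.*

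See [20, §1] for this formulation. It requires $S$ to contain the ramified primes and to generate the class group, as ours does.

In the next two statements, "polynomial" means polynomial in $\ell$ and $\log f$. Error probabilities are reduced by repetition.

**Lemma (Data).** – *In quantum polynomial time one can compute $M$, the $G$-module $E$, the $u_i$, the matrices $\bar P_\psi$, and every factor of the mirror formula other than $A(\psi)$ and $A(\rho)$. The Gauss sums can be computed to polynomially many digits.*

*Proof.* – Factor $f$, and split the sums $\sum_b\chi^a(b)\zeta_f^b$ into local sums. If $p\mid d$, the $p$-part of $f$ is at most $2d^2$, and we sum directly.

Otherwise the $p$-part is $p$. Let $\eta$ be a nontrivial local character, of order $e\mid d$. Evaluating $\eta$ at a primitive root identifies it as the power residue symbol for a known prime of $\mathbb Z[\zeta_e]$. Stickelberger's theorem then gives the ideal generated by $\tau(\eta)^e$, and $|\tau(\eta)^e|^2=p^e$. Lenstra–Silverberg determines $\tau(\eta)$ up to a $2e^2$-th root of unity, and van Dam–Seroussi determines that root.

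Fourier inversion now gives the periods $\sum_{\chi(b)=\zeta_d^j}\zeta_f^b$ numerically. They generate the field of $\chi$, because $\tau(\chi)\ne0$. Rounding gives their minimal polynomial. We obtain $M$, the action of $G$, the exact Gauss sums and, after factoring a discriminant, $O_M$.

Choose $\Sigma$, and apply Biasse–Song. Valuations, complex logarithms, $\ell$-adic logarithms and residues of unit parts are evaluated factor by factor on power products, to polynomial precision.

The regulator is bounded below by an absolute constant. So the exponents of $\sigma u$ on fundamental $S$-units are found by solving a linear system in the logarithms and rounding. The remaining root of unity is read from the complex argument. This gives the $G$-module $E$.

For $\mathfrak p$ above $p\in\Sigma$, the symbol $[\alpha,\mathfrak p]$ is found by raising the unit part of $\alpha$ to the power $(p-1)/\ell$ modulo $\mathfrak p$. Everything else is linear algebra over $\mathbb F_\ell$. ∎

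**Proposition (Conjugation).** – *For admissible non-real $\psi$, the number $A(\psi)/A(\bar\psi)$ can be computed exactly in quantum polynomial time.*

*Proof.* – Compute generators of $\operatorname{Hom}_G(X,E)$. Since $\mathbb Q\otimes X\cong\mathbb Q\otimes E$, a random combination $\phi$ with coefficients in $[1,10\operatorname{rank}X]$ is injective with probability at least $9/10$. Compute the two Fitting ideals in the strong Stark theorem, by factoring the orders of the finite modules and finding their lengths at each prime of $R$.

The $\psi$-part of $X$ has a basis consisting of the $e_\psi\mathfrak p$, together with $e_\psi w_\infty$ if $\psi$ is even. Here $w_\infty$ is the place given by $M\subset\mathbb C$. Let $\Phi$ be the matrix of $\phi$ from this basis to the basis $(e_\psi u_i)$. We have
$$\operatorname{Log}(e_\psi u)=\lambda_\infty(u)\,e_\psi w_\infty-\sum_{p\in\Sigma}\lambda_p(u)\log p\;e_\psi\mathfrak p .$$
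For even $\psi$ we have $L'(0,\bar\psi)=\frac12\tau(\bar\psi)L(1,\psi)$. Hence, for both parities,
$$L_S^*(0,\bar\psi)=2^{s-r}A(\psi)\Delta(\psi)\prod_{p\in\Sigma}\log p .$$
The number in the strong Stark theorem is therefore $\pm2^{r-s}\det\Phi/A(\psi)$. So we know the ideal $(A(\psi))$, and it has polynomial size.

The quotient $A(\psi)/A(\bar\psi)$ generates a known ideal, and its product with its complex conjugate is 1. Lenstra–Silverberg determines it up to an $m$-th root of unity. To find that root, it suffices to approximate $A(\psi)$ with relative error $1/(10m)$.

By (1), $A(\psi)\Delta(\psi)$ equals $\tau(\bar\psi)L(1,\psi)$, divided by $\pi i$ when $\psi$ is odd. The Sampling lemma approximates this product. It remains to bound $\Delta(\psi)$ from below.

For every conjugate $\psi'$ of $\psi$ we have $|\Delta(\psi')|\le2^{\rm poly}$. By (3), every conjugate of $A(\psi)$ therefore has modulus at least $2^{-\rm poly}$. The norm of $A(\psi)$ is at most $2^{\rm poly}$ in modulus, so $|A(\psi)|\le2^{\rm poly}$. Applying (3) again gives $|\Delta(\psi)|\ge2^{-\rm poly}$. Polynomially many digits of $\Delta(\psi)$ thus give the required relative precision. ∎

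*Proof of the main theorem.* – We may assume $f>1$ and $\chi(-1)=(-1)^k$. Let $K>k$ have the parity of $k$; its size is fixed below. Put
$$Q=L(1-K,\chi)^2/L(1-k,\chi)^2\in\mathbb Q(\zeta_d).$$

Take a prime $\ell>2K+1$ with $\ell\equiv1\pmod d$ and $\ell\nmid f$. For $(a,d)=1$ and $j=k,k+2,\dots,K-2$, consider the chain
$$\chi^a\omega^{j}\ \longrightarrow\ \chi^{-a}\omega^{-j}\ \longrightarrow\ \chi^a\omega^{j+1}\ \longrightarrow\ \chi^{-a}\omega^{-j-1}\ \longrightarrow\ \chi^a\omega^{j+2}.$$
All these characters are admissible and non-real. The first and third arrows are $\psi\mapsto\bar\psi$, and the Conjugation proposition gives the ratio of the two values of $A$. The second and fourth are $\psi\mapsto\omega\bar\psi$, and the mirror formula gives that ratio modulo $\ell$, up to sign.

Every $A$ in the chain is an $\ell$-adic unit. Multiplying the ratios, we obtain
$$A(\chi^a\omega^K)^2/A(\chi^a\omega^k)^2\pmod\ell .$$

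Discard $\ell$ if some $\det\bar P_{\chi^a\omega^k}$ vanishes. By (5), this happens only when $\ell$ divides the numerator of the norm of $L(1-k,\chi)$. By (1) and (2), the number of such primes is polynomial in $k$, $d$ and $\log f$.

For every other $\ell$, formula (5) gives the residues of all the conjugates of $Q$. As $\ell$ splits completely in $\mathbb Q(\zeta_d)$, these determine the coordinates of $Q$ modulo $\ell$ in the power basis.

By (1) and (2), those coordinates have numerators and denominators at most $2^B$, with $B$ polynomial in $K$, $d$ and $\log f$. Chinese remaindering and rational reconstruction recover them once the product of the retained primes exceeds $2^{2B+1}$. There are enough primes $\ell$ of polynomial size: apply Linnik's theorem to the moduli $dp'$, for successive primes $p'>2K+1$. Thus $Q$ is known exactly.

By (1), the conjugates of $Q$ give
$$L(k,\bar\chi^a)^2/L(K,\bar\chi^a)^2$$
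to any desired precision. The denominator is $1+O(2^{-K})$, and $\operatorname{Re}L(k,\bar\chi^a)\ge\frac14$. Taking the square root with positive real part therefore gives $L(k,\bar\chi^a)$ with error $O(2^{-K})$.

Another use of (1) gives every conjugate of $L(1-k,\chi)$ with error $O(k!\,f^k2^{-K})$. Choose $K$ to be a sufficiently large fixed polynomial in $k$, $d$ and $\log f$. We can then solve for the coordinates of the algebraic integer (2) and round them. ∎

## 5. Number theory

For $r\ge2$, write $(-1)^rn=Dg^2$ with $D$ a fundamental discriminant or 1. Cohen's number is
$$H(r,n)=L(1-r,\chi_D)\sum_{e\mid g}\mu(e)\chi_D(e)\,e^{r-1}\sigma_{2r-1}(g/e).$$
If there is no such decomposition, put $H(r,n)=0$. Also put $H(r,0)=\zeta(1-2r)$. By the main theorem and factoring, $H(r,n)$ is computable in quantum time polynomial in $r$ and $\log n$.

Cohen [6] showed that $\mathcal H_r=\sum H(r,n)q^n$ is a modular form of weight $r+\frac12$ on $\Gamma_0(4)$. The identities used in the next two proofs are classical in substance.

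**Corollary (Five and seven squares).** – *The numbers $r_5(n)$ and $r_7(n)$ are computable in quantum time polynomial in $\log n$.*

*Proof.* – Put $\theta=\sum_{n\in\mathbb Z}q^{n^2}$ and $F=\sum_{n\text{ odd}}\sigma_1(n)q^n$. For $r=2,3$, the space of forms of weight $r+\frac12$ has basis $\theta^{2r+1}$, $\theta^{2r-3}F$, and it is stable under $U_4$. Comparing the coefficients of $1$ and $q$ gives
$$r_5(n)=160H(2,n)-40H(2,4n),\qquad r_7(n)=-224H(3,n)-28H(3,4n).\qquad∎$$

**Corollary (Dumont's numbers).** – *For $k=5,7$, the number $r_k^{1(2)}(n)=c_k^{1(4)}(n)+c_k^{3(4)}(n)$ is computable in quantum time polynomial in $\log n$.*

*Proof.* – The number vanishes unless $n\equiv k\pmod8$. Put $x=\theta(q^4)$ and $y=\theta-x$. Jacobi's four-square formulas show that $F=xy(x^2+y^2)/2$, and that the part of $x^4$ with exponents congruent to 4 modulo 8 is $y^4/2$. Comparing two coefficients as before,
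$$120\,\mathcal H_2=x^5-5x^4y-5xy^4+y^5,\qquad-252\,\mathcal H_3=x^7+7x^4y^3+7x^3y^4+y^7.$$
Extracting the exponents congruent to 5, respectively 7, modulo 8 gives
$$r_5^{1(2)}(n)=-\tfrac52H(2,n),\qquad r_7^{1(2)}(n)=-\tfrac7{16}H(3,n).\qquad∎$$

A classical polynomial-time version of these results would factor RSA moduli. Indeed, for $n=pp'$ with distinct odd primes $p$ and $p'$,
$$r_5(n^2)=10\,(p^3-p+1)(p'^3-p'+1),$$
which is a cubic equation for $p+p'$.

**Corollary (Masses).** – *The mass of the genus of a positive definite integral lattice of rank at least 3, given by a Gram matrix, is computable exactly in quantum polynomial time.*

*Proof.* – In the Smith–Minkowski–Siegel formula [8], the local corrections come from Jordan decompositions at the primes dividing twice the determinant. By (1), the remaining factors are explicit constants, Bernoulli numbers and, in even rank $2r$, one value $L(1-r,\chi_D)$. ∎

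**Corollary (Tame kernels).** – *The order of $K_2$ of the ring of integers of a real quadratic field of discriminant $D$ is computable in quantum time polynomial in $\log D$.*

*Proof.* – For $D>8$ it equals $-2L(-1,\chi_D)$, by the Birch–Tate formula, which holds for real abelian fields [25]. ∎
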